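\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\TSpace}{TSpace}
\DeclareMathOperator{\dom}{dom}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}

\title{Cutting Planes: Superlinear Lower Bounds on Total Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the total space of cutting planes refutations, that is, the number of bits kept in memory. Galesi, Pudl\'ak, and Thapen (CCC'15) showed that every unsatisfiable CNF in $n$ variables can be refuted in total space $O(n^2)$ and asked whether linear total space always suffices.

We answer this question in the negative. Namely, we prove that the complete tree contradiction requires total space $\Omega(n^{7/5}/\log n)$. Furthermore, we show that resolution width lifts to cutting planes total space with a four-bit gadget. This gives explicit $12$-CNF formulas with $N$ variables and $O(N)$ clauses that require total space $\Omega(N^{11/10}/\log N)$. The bounds place no restriction on the coefficients or on the length of the refutation.
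\end{abstract}

\section{Introduction}

The cutting planes proof system~\cite{CCT} refutes a CNF formula by reasoning with linear inequalities over the integers. It simulates resolution, and it underlies many algorithms for integer programming and pseudo-Boolean solving.

The \emph{space} of a refutation~\cite{ET,ABRW} models the memory used by such an algorithm. One can count either the lines held in memory or their combined size. The second measure is called \emph{total space}. For resolution its worst-case behavior is known. Alekhnovich et al.~\cite{ABRW} proved a quadratic lower bound for the complete tree contradiction, and Bonacina, Galesi, and Thapen~\cite{BGT} proved one for random $k$-CNFs. Bonacina~\cite{Bon} then showed that the total space of a bounded-width formula is at least quadratic in its resolution width.

Cutting planes behaves very differently. Galesi, Pudl\'ak, and Thapen~\cite{GPT} showed that five lines of memory suffice for every unsatisfiable CNF. Their refutation stores a counter in coefficients of exponential magnitude and has total space $O(n^2)$, where $n$ is the number of variables. They asked whether every unsatisfiable CNF can be refuted in linear total space.

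To the best of our knowledge, no superlinear lower bound was known. Linear bounds follow from counting the distinct variables in memory, and~\cite{GPT} gives a superconstant bound on the number of lines when the coefficients are bounded by a constant. There are also strong length-space trade-offs~\cite{HN,GP,RNV,RMNPRV}. These apply only to short refutations, and they are derived from communication problems whose cost is at most linear in $n$.

\paragraph{Balanced tilings.}
Space lower bounds are usually proved by maintaining assignments that satisfy the current memory. Alekhnovich et al.~\cite{ABRW} maintain a product of small sets in which every variable can be flipped. For linear equations over $\bbF_2$, Gryaznov, Ovcharov, and Riazanov~\cite{GOR} move an assignment inside the solution space of a small linear system. The difficulty with inequalities is that a single line can depend on all the factors of a product, so no factor can simply be forgotten.

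We maintain a product whose factors, supported on disjoint \emph{tiles} of variables, are closed under negation. By convexity, any collection of factors can be replaced by assignments that contribute zero to every line in memory. We show that small memory always allows such a replacement with small tiles. As in~\cite{BGT,Bon}, we follow the refutation only until the first line that is falsified by a small partial assignment. Before that moment, every line that needs our attention occupies linearly many bits.

\paragraph{Formulas of bounded width.}
The complete tree contradiction has exponentially many clauses. In Section~\ref{sec:width} we treat formulas of linear size by combining tilings with the game characterization of resolution width~\cite{AD} and a stifled gadget~\cite{CMSS}. Two further problems arise. A tile must be able to contribute zero for \emph{every} value of its gadgets, and we arrange this by absorption, in the sense of~\cite{RRS}. Also, the memory may now contain many narrow lines, as well as lines with a few enormous coefficients. We satisfy such lines by creating slack.

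\subsection{Our contribution}

\begin{enumerate}
\item We prove that the complete tree contradiction in $n$ variables requires cutting planes total space $\Omega(n^{7/5}/\log n)$ (Theorem~\ref{thm:ct}). This answers the question of~\cite{GPT}.
\item We prove that if a bounded-width formula in $n$ variables requires resolution width more than $w$, then its composition with a fixed four-bit gadget requires total space $\Omega(w^{11/10}/\log n)-w$ (Theorem~\ref{thm:lift}).
\item We obtain explicit formulas of bounded width for which the memory needed by cutting planes is polynomially larger than the formula itself (Corollary~\ref{cor:tseitin}).
\end{enumerate}

We do not determine the optimal exponent. It remains open whether the $O(n^2)$ upper bound is tight.

\section{Preliminaries}

All logarithms are binary.

\subsection{Cutting planes}

A \emph{line} is an inequality $\sum_v c_vx_v\ge d_0$ with integer coefficients in $0/1$ variables. A clause is represented by the line saying that the sum of its literals is at least $1$, where $\neg x$ stands for $1-x$. The \emph{axioms} for a CNF formula $\phi$ are its clauses and the lines $x_v\ge0$ and $-x_v\ge-1$. There are two rules:
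\begin{enumerate}
\item The \textbf{Linear combination rule} derives any nonnegative integer combination of available lines.
\item The \textbf{Cut rule} derives $\sum_v c_vx_v\ge\lceil d_0/q\rceil$ from $\sum_v qc_vx_v\ge d_0$, where $q$ is a positive integer.
\end{enumerate}

In the proofs we use the variables $\xi_v=2x_v-1$. Assignments then take values $\pm1$, and a line takes the form $c\cdot\xi\ge d$ with the same vector $c$. For a partial assignment $\beta$, the sum $c\cdot\beta$ is taken over the domain of $\beta$. We say that $\beta$ \emph{falsifies} a line if all its total extensions violate the line.

\subsection{Space complexity}

A \emph{configuration} is a set of lines. A refutation of $\phi$ is a sequence of configurations $S_0,\dots,S_T$, where $S_0$ is empty, $S_T$ contains $0\ge1$, and each $S_t$ is obtained from $S_{t-1}$ by one of the following operations:
\begin{itemize}
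\item \textbf{Download}: add an axiom.
\item \textbf{Erasure}: remove a line.
\item \textbf{Inference}: choose two nonnegative linear combinations of the lines of $S_{t-1}$, and add any line that holds at every Boolean point where both combinations hold.
\end{itemize}
The inference operation includes both rules above, as well as semantic inference from two premises.

The \emph{size} of a line is $\sum_v\lceil\log(1+|c_v|)\rceil$. The \emph{total space} of a refutation is the maximum over $t$ of the sum of the sizes of the lines in $S_t$. We write $\TSpace(\phi)$ for its minimum over all refutations of $\phi$. We do not charge for signs, constant terms, or names of variables, so our lower bounds also hold when these are counted.

\subsection{Sketches}

A \emph{sketch} is an integer matrix $A$ with a column $a_v$ for each variable $v$. For a positive integer $K$, we say that $A$ \emph{has at most $K$ bits} if the vectors $A\varepsilon$, with all $\varepsilon_v\in\{-1,0,1\}$, take at most $2^K$ values. If $A$ has at most $N$ columns and the entries of row $j$ are at most $W_j$ in absolute value, then this holds whenever
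\begin{equation}\label{eq:bits}
K\ge\sum_j\log(2NW_j+1).
\end{equation}

An assignment $\xi$ to a set $U$ of variables is \emph{balanced} if $\sum_{v\in U}\xi_va_v=0$. The set $U$ is \emph{balanced} if it has a balanced assignment.

\begin{lemma}\label{lem:pigeon}
If $A$ has at most $K$ bits, then any $K+1$ variables contain a nonempty balanced subset.
\end{lemma}
\begin{proof}
Two of the $2^{K+1}$ subsets have the same sum of columns. Their symmetric difference is balanced.
\end{proof}

Balanced assignments are useful because of the following observation.

\begin{lemma}\label{lem:convex}
Let $P_1$ and $P_2$ be sets of assignments to complementary sets of variables, where $P_2$ is nonempty and closed under negation. If $c\cdot\xi\ge d$ holds on $P_1\times P_2$, then it holds at every point $(\beta,\zeta)$ with $\beta\in P_1$ and $c\cdot\zeta=0$.
\end{lemma}
\begin{proof}
Take $\eta\in P_2$. Averaging the inequality at $(\beta,\eta)$ and $(\beta,-\eta)$ gives $c\cdot\beta\ge d$.
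\end{proof}

\subsection{Resolution width}

We need one direction of the characterization of Atserias and Dalmau.

\begin{lemma}[\cite{AD}]\label{lem:ad}
Let $F$ be a $k$-CNF that has no resolution refutation of width at most $w$, where $w\ge k$. Then there is a nonempty family $\calH$ of partial assignments such that:
\begin{enumerate}
\item No member of $\calH$ falsifies a clause of $F$.
\item $\calH$ is closed under restriction to smaller domains.
\item If $\rho\in\calH$, $I\supseteq\dom\rho$, and $|I|\le w$, then $\rho$ has an extension in $\calH$ with domain $I$.
\end{enumerate}
\end{lemma}

\section{Balanced tilings}

Fix a sketch with at most $K$ bits. Let $p(U)$ be the probability that a uniformly random assignment to $U$ is balanced. We first show that a set with many balanced assignments splits into small balanced sets.

\begin{lemma}\label{lem:split}
If $\Delta\ge1$ and $p(U)\ge2^{1-\Delta}$, then $U$ can be partitioned into balanced sets of size at most $22\sqrt{|U|\Delta}$.
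\end{lemma}
\begin{proof}
We start with a single split. Let $u=|U|$, and let $\xi,\xi'$ be independent uniform assignments to $U$. Let $U_1$ be the set where they agree, and let $U_2=U\setminus U_1$. The set $U_1$ is uniform and independent of $\xi$. Both $\xi$ and $\xi'$ are balanced if and only if $\xi$ is balanced on each of $U_1$ and $U_2$. Hence
\[
\mathbb{E}\,[p(U_1)p(U_2)]=p(U)^2\ge2^{2-2\Delta}.
\]
By Hoeffding's inequality, $|U_1|$ differs from $u/2$ by more than $2\sqrt{u\Delta}$ with probability at most $2e^{-8\Delta}\le2^{1-2\Delta}$. So there is a partition satisfying
\[
|U_i|\le\frac u2\Bigl(1+4\sqrt{\Delta/u}\Bigr)
\quad\text{and}\quad p(U_i)\ge2^{1-2\Delta}\qquad(i=1,2).
\]

Apply this step recursively, with parameter $\Delta_j=2^j\Delta$ at depth $j$. We stop splitting a set at depth $j$ when its size is less than $64\Delta_j$. All the resulting sets are balanced.

Consider a branch with sizes $u_0\ge u_1\ge\dots\ge u_J$. For $j<J$, the numbers $\gamma_j=\sqrt{\Delta_j/u_j}$ are at most $1/8$ and grow by a factor of at least $\sqrt2$ at each step. Thus their sum is less than $1/2$, and
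\[
u_J\Delta_J\le u\Delta\prod_{j<J}(1+4\gamma_j)\le e^2u\Delta .
\]
Since $u_J<64\Delta_J$, we get $u_J\le8e\sqrt{u\Delta}\le22\sqrt{u\Delta}$.
\end{proof}

\begin{lemma}\label{lem:tile}
Among any $K+1$ pairwise disjoint sets of variables there is a nonempty subfamily whose union can be partitioned into balanced sets of size at most $22(K+1)^{3/2}$.
\end{lemma}
\begin{proof}
Using Lemma~\ref{lem:pigeon}, remove balanced subsets of size at most $K+1$ from the $j$th set until the remainder $D_j$ has at most $K$ variables.

Choose a uniformly random $J\subseteq[K+1]$ and a uniformly random assignment $\xi$ to $D_J=\bigcup_{j\in J}D_j$. The characteristic function of $Y=\sum_{v\in D_J}\xi_va_v$ is
\[
\mathbb{E}\,e^{2\pi i\langle\theta,Y\rangle}
=\prod_{j=1}^{K+1}\frac{1+\prod_{v\in D_j}\cos(2\pi\langle\theta,a_v\rangle)}{2}\ge0 .
\]
By Fourier inversion, $0$ is a most likely value of $Y$. Therefore $\Pr[Y=0]\ge2^{-K}$.

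The event $J=\emptyset$ has probability $2^{-K-1}$, so some nonempty $J$ satisfies $p(D_J)\ge2^{-K-1}$. We have $|D_J|\le K(K+1)$. Lemma~\ref{lem:split} with $\Delta=K+2$ partitions $D_J$ into balanced sets of size at most $22\sqrt{K(K+1)(K+2)}\le22(K+1)^{3/2}$. Together with the subsets removed from the sets indexed by $J$, they form the required partition.
\end{proof}

\subsection{Application: the complete tree contradiction}

The formula $\CT_n$ consists of all $2^n$ clauses that mention each of $n$ variables exactly once. Every such clause excludes a single assignment. Let $n\ge2$ and $h=\lfloor n/2\rfloor$.

\begin{lemma}\label{lem:truncate}
Let $S$ be a configuration whose lines have sizes summing to at most $s>0$. Suppose that no line of $S$ is falsified by an assignment to $h$ variables. Then $S$ has the same Boolean solutions as a set of lines whose coefficient matrix has at most $\lceil(s/h)\log(4n^2)\rceil$ bits.
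\end{lemma}
\begin{proof}
Write a line of $S$ as $\sum_i w_iy_i\ge d_0$, where the $y_i$ are $0/1$ literals of distinct variables and $w_1\ge\dots\ge w_n\ge0$. If $d_0\le0$, we omit the line.

Otherwise, let $\omega=w_{h+1}$. Setting $y_1=\dots=y_h=0$ does not falsify the line, so $1\le d_0\le n\omega$. In particular $\omega\ge1$, and the size of the line is at least $h\log(1+\omega)$. Replacing each $w_i$ by $\min(w_i,d_0)$ preserves the Boolean solutions. The new row contributes at most
\[
\log(2n^2\omega+1)\le\log(4n^2)\log(1+\omega)
\]
to~\eqref{eq:bits}. It remains to sum over the lines.
\end{proof}

\begin{theorem}\label{thm:ct}
$\TSpace(\CT_n)=\Omega(n^{7/5}/\log n)$. This holds even if an inference may add any line that is semantically implied by the whole configuration.
\end{theorem}
\begin{proof}
Consider a refutation of total space $s$. Let $S_\tau$ be its first configuration containing a line that is falsified by some assignment $\alpha$ to $h$ variables. It exists because $0\ge1$ is such a line. No axiom has this property, so the line is added by an inference.

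Put $K=\lceil(s/h)\log(4n^2)\rceil$ and $b=22(K+1)^{3/2}$. Assume, for contradiction, that
\begin{equation}\label{eq:ct}
n-h>(2K+1)b.
\end{equation}
A \emph{tiling} is a partition of the variables outside $\dom\alpha$ into nonempty tiles of size at most $2b$, together with an assignment $\eta_B$ to each tile $B$. It defines the nonempty set
\[
\Pi=\{\alpha\}\times\prod_B\{\eta_B,-\eta_B\}.
\]
We show by induction that for every $t<\tau$ there is a tiling such that $S_t$ holds on $\Pi$. For $t=0$, take singleton tiles. Erasures, inferences, and downloads of Boolean axioms require no change.

Suppose that $S_t$ is obtained by downloading the clause that excludes a point $\xi^*$. We first find a tiling that satisfies $S_{t-1}$ and has two tiles of size at most $b$. There are two cases.
\begin{enumerate}
\item At most $K$ tiles have size greater than $b$. By~\eqref{eq:ct}, the other tiles contain more than $b$ variables, so there are at least two of them.
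\item At least $K+1$ tiles have size greater than $b$. Apply Lemma~\ref{lem:tile} to $K+1$ of them, with the sketch given by Lemma~\ref{lem:truncate} for $S_{t-1}$. Replace the chosen tiles by the balanced sets, each with a balanced assignment. There are at least two new tiles, since together they contain more than $b$ variables. By Lemma~\ref{lem:convex}, the lines given by Lemma~\ref{lem:truncate} still hold on $\Pi$. Hence so does $S_{t-1}$.
\end{enumerate}
Let $B$ and $B'$ be two tiles of size at most $b$. The sets $\{\pm(\eta_B,\eta_{B'})\}$ and $\{\pm(\eta_B,-\eta_{B'})\}$ are disjoint, so one of them does not contain the restriction of $\xi^*$ to $B\cup B'$. Merge $B$ and $B'$ into one tile carrying this set. The set $\Pi$ shrinks and no longer contains $\xi^*$, which completes the induction.

By soundness, the line inferred at time $\tau$ holds on the last set $\Pi$. This is impossible, since every point of $\Pi$ extends $\alpha$. Thus~\eqref{eq:ct} fails, and $n/2\le44(K+1)^{5/2}$. It follows that $K=\Omega(n^{2/5})$ and $s=\Omega(n^{7/5}/\log n)$.
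\end{proof}

\section{Width and Total Space}\label{sec:width}

Let $g$ be the function of four bits that equals $1$ if and only if its input is nondecreasing or nonincreasing. We view it as a map $\{\pm1\}^4\to\{0,1\}$, so that $g(-\xi)=g(\xi)$. This function is \emph{stifled}~\cite{CMSS}: for each coordinate and each value, there are two inputs with that value which differ only in that coordinate. In $0/1$ notation, such pairs are the following.
\[
\begin{array}{c|cccc}
\text{coordinate}&1&2&3&4\\\hline
g=1&0111,\ 1111&0011,\ 0111&0001,\ 0011&0000,\ 0001\\
g=0&0101,\ 1101&0010,\ 0110&0100,\ 0110&0100,\ 0101
\end{array}
\]
Combining the two properties, we get the only further fact about $g$ that we need.
\begin{itemize}
\item[(G)] For each coordinate and each $z\in\{0,1\}$ there is an assignment $y$ to the other three coordinates such that all four points $(\pm y,\pm1)$ lie in $g^{-1}(z)$.
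\end{itemize}

Let $F$ be a $k$-CNF in the variables $z_1,\dots,z_n$. We replace each $z_i$ by $g$ applied to a \emph{block} of four new variables, and we identify the block with $i$. For an assignment $\beta$ to some blocks, $g(\beta)$ denotes the induced assignment to the corresponding variables $z_i$. For each clause $C$ of $F$ and each assignment $\beta$ to the blocks of $C$ such that $g(\beta)$ falsifies $C$, the formula $F\circ g$ contains the clause that excludes $\beta$. Thus $F\circ g$ is a $4k$-CNF with at most $8^k$ clauses for each clause of $F$.

\subsection{Flexible tiles}

Fix a sketch with at most $K$ bits, where $K\ge2$, and put
\[
Q=8K^4,\qquad b=11K^4 .
\]
A set $B$ of blocks is \emph{flexible} if for every $z\in\{0,1\}^B$ there is a balanced assignment $\xi$ to the variables of $B$ with $g(\xi)=z$. A \emph{labeling} assigns a vector in $\bbF_2^K$ to each block. The label of a set of blocks is the sum of the labels of its elements.

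\begin{lemma}\label{lem:absorb}
Consider a family of pairwise disjoint nonempty sets of blocks, called groups, and a labeling $\lambda$. One can discard at most $Q$ groups so that the union $U$ of the others satisfies the following.
\begin{enumerate}
\item $\lambda(U)=0$.
\item There are a set $E\subseteq U$ with $|E|\le6K^3$ and a labeling $\pi$ with $\pi(U)=0$ such that every $B$ with $E\subseteq B\subseteq U$ and $\pi(B)=0$ is flexible.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{copy} of a variable $v$ is a set $J$ of at most $K$ variables from pairwise distinct groups, together with signs $\sigma_u$ such that $\sum_{u\in J}\sigma_ua_u=a_v$. We allow $J$ to be empty.

\emph{Step 1: making copies plentiful.} Suppose that there are a variable $v$ in a remaining group and a set $Z$ of at most $7K^3$ remaining groups such that no copy of $v$ lies in the remaining groups outside $Z$. Then we discard $Z$ and the group of $v$, and repeat.

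This process has at most $K$ rounds. Otherwise, by Lemma~\ref{lem:pigeon}, the variables $v_1,\dots,v_{K+1}$ of the first $K+1$ rounds contain a nonempty balanced subset. Let $v_j$ be its earliest element. The other elements, with suitable signs, form a copy of $v_j$ in groups that survive round $j$. This contradicts the choice of $v_j$. Let $\mathcal{G}$ be the family of surviving groups.

\emph{Step 2: fixing parities.} Among the variables in the groups of $\mathcal{G}$, choose a maximal set $X$ that has no nonempty balanced subset. Then $|X|\le K$. By maximality, for each variable $v$ in these groups we can fix $e_v\in\{-1,0,1\}^X$ with
\[
a_v=\sum_{p\in X}e_{v,p}\,a_p .
\]
Define $\pi(v)=e_v\bmod2$, padded with zeros to length $K$. Extend $\pi$ to sets of variables, and so to blocks, by summation.

The vector $\sum_{G\in\mathcal{G}}(\pi(G),\lambda(G))$ lies in $\bbF_2^{2K}$, so it equals the sum of at most $2K$ of its summands. Discard the corresponding groups, and let $U$ be the union of the rest. Then $\pi(U)=\lambda(U)=0$. In total, we have discarded at most $K(7K^3+1)+2K\le Q$ groups.

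\emph{Step 3: reserving copies.} For each $p\in X$, choose $6K$ copies of $p$ one at a time. Each copy must avoid the groups discarded in Step~2 and the groups used by all earlier copies. There are at most $2K+6K^3\le7K^3$ groups to avoid, so Step~1 guarantees that this is possible.

Associate with a copy $J$ the vector $(1,\pi(J))\in\bbF_2^{K+1}$. For each $p$, we can drop at most $K+1$ of its copies so that the vectors of the others sum to zero. The number of copies of $p$ that remain is even and at least $4K$.

Call the variables of the remaining copies \emph{reserved}. Their labels sum to zero, and each block contains at most one of them. Let $E$ be the set of blocks that contain a reserved variable. Then $E\subseteq U$ and $|E|\le6K^3$.

\emph{Step 4: flexibility.} Let $E\subseteq B\subseteq U$ with $\pi(B)=0$, and let $z\in\{0,1\}^B$. In each block $i\in B$, assign the unreserved variables so that $g$ takes the value $z_i$ regardless of the reserved variable, if there is one. This is possible by (G), and it remains true if the assignment to the block is negated. Let $y_i=\sum_v\xi_ve_v$, where $v$ ranges over the unreserved variables of block $i$. Then $\|y_i\|_\infty\le4$.

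We choose which blocks to negate by the standard rounding argument from discrepancy theory (cf.~\cite{BF}). The polytope $\{r\in[-1,1]^B:\sum_ir_iy_i=0\}$ contains the origin. A vertex of it has at most $|X|\le K$ coordinates different from $\pm1$. Rounding them to the nearest sign gives $r\in\{\pm1\}^B$ such that $y=\sum_ir_iy_i$ satisfies $\|y\|_\infty\le4K$. Multiply the assignment to block $i$ by $r_i$.

The unreserved variables now contribute $\sum_py_{(p)}a_p$ to the sketch, where $y_{(p)}$ is the coordinate of $y$ indexed by $p$. Every $y_{(p)}$ is even, because $\pi(B)=0$ and the labels of the reserved variables sum to zero. Each copy of $p$ can be assigned so that it contributes either $a_p$ or $-a_p$. Since their number is even and at least $4K$, the copies of $p$ can together contribute $-y_{(p)}a_p$. The resulting assignment is balanced, and $g$ maps it to $z$.
\end{proof}

\begin{lemma}\label{lem:flex}
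From any family of pairwise disjoint nonempty sets of blocks one can discard at most $Q$ sets so that the union of the others can be partitioned into flexible sets of at most $b$ blocks.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:absorb} with $\lambda=0$ to obtain $U$, $E$, and $\pi$.

While $U\setminus E$ has more than $Q$ unused blocks, take $Q+1$ of them as singleton groups and apply Lemma~\ref{lem:absorb} to them with $\pi$ in the role of $\lambda$. This gives a nonempty flexible set $U'$ with $|U'|\le Q+1$ and $\pi(U')=0$. Add $U'$ to the partition and mark its blocks as used.

At the end, the set of unused blocks of $U$ contains $E$ and has $\pi$-label zero. Hence it is flexible. Its size is at most $Q+6K^3\le b$.
\end{proof}

\subsection{Safe inequalities}

From now on, suppose that $F$ is unsatisfiable and has no resolution refutation of width at most $w$, where $w\ge3k$. In particular, $n>w$. Let $\calH$ be given by Lemma~\ref{lem:ad}, and put $h=\lfloor w/3\rfloor$.

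An assignment $\beta$ to a set of blocks is \emph{legal} if $g(\beta)\in\calH$. A line is \emph{exposed} if it is falsified by a legal assignment to at most $h$ blocks. The line $0\ge1$ is exposed, and no axiom for $F\circ g$ is exposed.

The \emph{weight} of a block $i$ in an inequality $c\cdot\xi\ge d$ is $\mu(i)=\max_{v\in i}|c_v|$. The inequality is \emph{$\omega$-safe} if every legal assignment $\beta$ to a set $I$ of at most $2h$ blocks satisfies
\begin{equation}\label{eq:safe}
c\cdot\beta-\sum_{i\notin I}\mu(i)\ \ge\ d-8n\omega .
\end{equation}

\begin{lemma}\label{lem:safe}
A line that is not exposed is $\omega$-safe, where $\omega$ is the $(h+1)$st largest weight of a block in it. A nonnegative linear combination of $0$-safe inequalities is $0$-safe.
\end{lemma}
\begin{proof}
Let $M$ consist of $h$ blocks of largest weight, and let $\beta$ and $I$ be as in~\eqref{eq:safe}. Since $|I\cup M|\le w$, we can extend $g(\beta)$ to some $\rho\in\calH$ with domain $I\cup M$. By (G), each block $i\in M\setminus I$ has an assignment with value $\rho(i)$ that contributes at most $-\mu(i)$ to $c\cdot\xi$. These assignments, together with $\beta$ on $M\cap I$, form a legal assignment $\beta'$ to $M$.

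The assignment $\beta'$ does not falsify the line, so $c\cdot\beta'+4n\omega\ge d$. On the left side of~\eqref{eq:safe}, the blocks in $M$ contribute at least $c\cdot\beta'$, and every other block contributes at least $-4\omega$. This proves the first statement.

The second statement holds because $\mu(i)$ is a seminorm of $c$.
\end{proof}

\subsection{Maintaining a product of assignments}

Fix a legal assignment $\alpha$ to a set $I_0$ of at most $h$ blocks. Let $K$, $Q$, and $b$ be as above. A \emph{state} consists of the following data.
\begin{enumerate}
\item A partition of the blocks outside $I_0$ into tiles of at most $2b$ blocks. Each tile is either \emph{held} or \emph{free}. The held tiles contain at most $h$ blocks in total.
\item An assignment $\rho\in\calH$ that extends $g(\alpha)$. Its domain is the union of $I_0$ and the held tiles.
\item For each tile $B$, a nonempty set $P_B$ of assignments to $B$ that is closed under negation. If $B$ is held, then $g(P_B)=\{\rho|_B\}$. If $B$ is free, then $g(P_B)=\{0,1\}^B$.
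\end{enumerate}
A state defines the nonempty set $\Pi=\{\alpha\}\times\prod_BP_B$. Every point of $\Pi$ restricts to a legal assignment on $\dom\rho$, and $|\dom\rho|\le2h$.

We use two operations. Both produce a state, provided that the held tiles still contain at most $h$ blocks afterwards.
\begin{itemize}
\item \textbf{Holding} a free tile $B$. Extend $\rho$ to $B$ inside $\calH$, and keep only those $\eta\in P_B$ with $g(\eta)=\rho|_B$. This only shrinks $\Pi$.
\item \textbf{Retiling}, given a sketch $A$ with at most $K$ bits and a family of \emph{protected} tiles. Apply Lemma~\ref{lem:flex} to the unprotected tiles. Keep the protected tiles and the at most $Q$ discarded tiles. Replace the other tiles by the flexible sets, which we call \emph{fresh} tiles. A fresh tile $B$ is free, and $P_B$ consists of all its balanced assignments. Remove the blocks of fresh tiles from the domain of $\rho$, and then hold every kept tile that is not already held.
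\end{itemize}
Lemma~\ref{lem:convex} gives the following property.
\begin{itemize}
\item[(R)] Suppose that an inequality holds on $\Pi$ before retiling, and that on the fresh tiles its coefficients vanish or agree with a row of $A$. Then it holds on $\Pi$ after retiling.
\end{itemize}

The next lemma is the main step. It allows us to satisfy new $0$-safe inequalities, whatever their coefficients are.

\begin{lemma}\label{lem:update}
Let $\calL$ be a set of $L\ge1$ inequalities, where each $\ell\in\calL$ is $\omega_\ell$-safe for an integer $\omega_\ell\ge0$. Suppose that
\begin{equation}\label{eq:param}
L\log(128n^2)+\sum_{\ell\in\calL}\log(1+\omega_\ell)\le K
\qquad\text{and}\qquad 1452K^{10}\le h .
\end{equation}
Suppose also that the inequalities with $\omega_\ell>0$ have integer coefficients and hold on the set $\Pi$ of some state. Then there is a state such that all of $\calL$ holds on its set $\Pi$.
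\end{lemma}
\begin{proof}
Call a block \emph{heavy} for $\ell$ if its weight in $\ell$ exceeds $16n\omega_\ell$. The \emph{light row} of $\ell$ is its coefficient vector with the entries in heavy blocks replaced by zeros.

We will retile twice. Each sketch will have $4n$ columns and at most one row for each $\ell$, with integer entries of absolute value at most $\max(16n\omega_\ell,4n)$. By~\eqref{eq:bits} and~\eqref{eq:param}, such a sketch has at most $K$ bits. We check the bound on held blocks at the end.

\emph{Step 1: protecting tiles.} Initially no tile is protected. While there is an $\ell\in\calL$ for which the number of unprotected tiles containing a heavy block is between $1$ and $Q+2Lb$, protect these tiles. This happens at most once for each $\ell$, so at most $L(Q+2Lb)$ tiles are protected.

Call $\ell$ \emph{closed} if no unprotected tile contains a heavy block for $\ell$, and \emph{open} otherwise. For an open $\ell$, there are more than $Q+2Lb$ such tiles.

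\emph{Step 2: the first retiling.} Retile using the light rows of the closed inequalities. Every closed $\ell$ now holds on $\Pi$. If $\omega_\ell>0$, this follows from (R). If $\omega_\ell=0$, then all blocks of nonzero weight lie in $\dom\rho$, and it follows from~\eqref{eq:safe}.

For each open $\ell$, more than $2Lb$ heavy blocks lie in fresh tiles. Hence more than $2L$ fresh tiles contain a heavy block for $\ell$. At this point, the free tiles are exactly the fresh ones.

\emph{Step 3: creating slack.} Process the open inequalities in turn. Let $\ell$ be $c\cdot\xi\ge d$, and define the weight of a tile as the maximum weight of its blocks in $\ell$. Choose two free tiles $B_\ell$ and $B'_\ell$ of largest weight, and let $m_\ell$ be the smaller of their two weights. Fewer than $2L$ fresh tiles were taken by earlier inequalities, so
\begin{equation}\label{eq:slack}
m_\ell>16n\omega_\ell .
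\end{equation}
Hold both tiles. Choose $\eta\in P_{B_\ell}$ and $\eta'\in P_{B'_\ell}$ with $c\cdot\eta\ge0\ge c\cdot\eta'$. Merge the two tiles into one held tile carrying the set $\{\pm(\eta,\eta')\}$. It has at most $2b$ blocks, and $\Pi$ only shrinks.

From now on, every block in a free tile has weight at most $m_\ell$ in $\ell$. Moreover, at every point of $\Pi$, at least one of $B_\ell$ and $B'_\ell$ makes a nonnegative contribution to $c\cdot\xi$.

\emph{Step 4: the second retiling.} Protect all held tiles and retile again. For each closed inequality, use its light row. These inequalities continue to hold by (R). For each open inequality $\ell$, use the row $r$ in which $r_v$ is an integer nearest to $4nc_v/m_\ell$ for $v$ in a free tile, and $r_v=0$ elsewhere. Note that $|r_v|\le4n$.

We claim that every open $\ell$ now holds on $\Pi$. Write a point of $\Pi$ as $(\beta,\zeta)$, where $\beta$ is its restriction to $\dom\rho$. Since $r\cdot\zeta=0$, we have
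\[
|c\cdot\zeta|=\Bigl|\Bigl(c-\frac{m_\ell}{4n}\,r\Bigr)\cdot\zeta\Bigr|
\le4n\cdot\frac{m_\ell}{8n}=\frac{m_\ell}2 .
\]
Remove from $\beta$ one of $B_\ell$ and $B'_\ell$ whose contribution is nonnegative, and call the result $\beta^-$. It is legal, and it leaves unassigned a block of weight at least $m_\ell$. By~\eqref{eq:safe},
\[
c\cdot\beta\ge c\cdot\beta^-\ge d-8n\omega_\ell+m_\ell .
\]
Together with~\eqref{eq:slack}, this gives $c\cdot\beta+c\cdot\zeta\ge d-8n\omega_\ell+m_\ell/2\ge d$.

Finally, at every moment from Step~2 onwards, the number of held tiles is at most
\[
L(Q+2Lb)+Q+2L+Q\le6L^2b .
\]
Since $L\le K$, they contain at most $12L^2b^2\le1452K^{10}\le h$ blocks. Hence all the operations were allowed.
\end{proof}

We can now prove the relation between width and total space.

\begin{theorem}\label{thm:lift}
There is a constant $\delta>0$ with the following property. Let $F$ be an unsatisfiable $k$-CNF in $n$ variables that has no resolution refutation of width at most $w$, where $w\ge3k$. Then
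\[
\TSpace(F\circ g)\ \ge\ \frac{\delta\,w^{11/10}}{\log n}-w .
\]
\end{theorem}
\begin{proof}
Consider a refutation of $F\circ g$ of total space $s$. Let $S_\tau$ be its first configuration containing an exposed line. This line is added by an inference. Let $\alpha$ be a legal assignment to at most $h$ blocks that falsifies it.

For a line $\ell$ that appears before time $\tau$, let $\omega_\ell$ be the $(h+1)$st largest weight of a block in $\ell$. By Lemma~\ref{lem:safe}, the line is $\omega_\ell$-safe. Call it \emph{wide} if $\omega_\ell>0$ and \emph{narrow} otherwise. All axioms are narrow, since $k\le h$.

A wide line has size at least $h\log(1+\omega_\ell)\ge h$. Hence each configuration before $S_\tau$ has at most $s/h$ wide lines, and the sum of $\log(1+\omega_\ell)$ over them is at most $s/h$. Put
\[
K=\bigl\lceil(s/h+2)\log(256n^2)\bigr\rceil ,
\]
and assume, for contradiction, that $1452K^{10}\le h$.

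We show by induction that for every $t<\tau$ there is a state such that all wide lines of $S_t$ hold on $\Pi$. For $t=0$, make each block outside $\dom\alpha$ a free tile carrying all of its assignments. Downloads and erasures require no change.

Consider an inference at time $t\le\tau$. It uses two nonnegative combinations of lines of $S_{t-1}$. Let $\sigma_1$ and $\sigma_2$ be the parts of these combinations that come from narrow lines. They are $0$-safe by Lemma~\ref{lem:safe}. Apply Lemma~\ref{lem:update} to $\sigma_1$, $\sigma_2$, and the wide lines of $S_{t-1}$. Condition~\eqref{eq:param} holds by the choice of $K$. In the resulting state, the wide lines of $S_{t-1}$ and both combinations hold on $\Pi$. Hence so does the inferred line.

For $t<\tau$, this completes the induction. For $t=\tau$, it is a contradiction, since $\Pi$ is nonempty and all its points extend $\alpha$.

Therefore $K>(h/1452)^{1/10}$, which gives
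\[
s\ \ge\ \frac{h\,(h/1452)^{1/10}}{\log(256n^2)}-3h .
\]
The theorem follows, because $w/5\le h\le w/3$.
\end{proof}

\subsection{Applications}

Ben-Sasson and Wigderson~\cite{BW} proved that the following $3$-CNFs, in $n$ variables and with $O(n)$ clauses, require resolution width $\Omega(n)$:
\begin{enumerate}
\item Unsatisfiable Tseitin formulas on a family of $3$-regular expanders.
\item With high probability, random $3$-CNFs whose clause density is a sufficiently large constant.
\end{enumerate}

\begin{corollary}\label{cor:tseitin}
There is an explicit family of unsatisfiable $12$-CNFs with $N$ variables and $O(N)$ clauses that require cutting planes total space $\Omega(N^{11/10}/\log N)$. The same bound holds with high probability for $F\circ g$, where $F$ is a random $3$-CNF of sufficiently large constant density in $N/4$ variables.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:lift} to the formulas above, using an explicit family of expanders in the first case.
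\end{proof}

These formulas can be written down in $O(N\log N)$ bits. Thus every cutting planes refutation of them needs polynomially more memory than the input occupies.

\end{document}
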